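\documentclass[11pt,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deft}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dO}{\partial\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The full DN map from partial measurements]{Stable determination of the full Dirichlet--Neumann map from partial measurements, for Lipschitz metrics and bounded magnetic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

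\begin{abstract}
Consider a self-adjoint magnetic Schr\"odinger operator in a domain of $\R^n$, $n\ge3$, with connected boundary. Its principal part is unknown and anisotropic, Lipschitz near the boundary and only measurable inside. We prove that Neumann measurements on an arbitrarily small open set determine the whole Dirichlet--Neumann map, up to a multiplication operator which the conformal gauge makes unavoidable. The determination is H\"older stable away from the diagonal and logarithmically stable up to it. For the Euclidean principal part we deduce that the magnetic field and the electric potential are recovered in all of the domain with a single logarithm. No geometric condition on the measurement set and no knowledge of the potentials near the boundary are needed.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge 3$, be a bounded domain whose boundary is smooth and connected. We study the anisotropic magnetic Schr\"odinger operator
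\[
\cL=(D+A)\cdot a\,(D+A)+q,\qquad D=-i\nabla,
\]
where $a$ is a real symmetric positive matrix function and the potentials $A$ and $q$ are bounded and complex valued. A Riemannian metric $g$ corresponds to $a=(\det g)^{1/2}g^{-1}$. All pairings in this paper are bilinear. The form of $\cL$ is
\begin{equation}\label{form}
\begin{aligned}
\cE(u,v)&=\int_\Omega a(\nabla u+iAu)\cdot(\nabla v-iAv)+quv\,dx\\
&=\int_\Omega a\nabla u\cdot\nabla v+W\cdot(u\nabla v-v\nabla u)+Vuv\,dx,
\end{aligned}
\end{equation}
with $W=iaA$ and $V=aA\cdot A+q$. The transpose $\cL^t$ is obtained by changing the sign of $A$. When the Dirichlet problem is well posed, let $u^h$ be the solution of $\cL u=0$ with trace $h$. The Dirichlet--Neumann (DN) map $\Lambda:H^{1/2}(\dO)\to H^{-1/2}(\dO)$ is given by $\la\Lambda h,k\ra=\cE(u^h,\tilde k)$, where $\tilde k\in H^1(\Omega)$ is any extension of $k$.

Fix a nonempty open set $F\subset\dO$. We compare two kinds of data.
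\begin{itemize}
\item Full data: the current $\Lambda h$ is known on $\dO$ for every $h$.
\item Partial data: the current $\Lambda h$ is known only on $F$ for every $h$.
\end{itemize}
The second kind is the one studied in \cite{BU,KSU,DKSU,PRT}, where $F$ must contain an illuminated face of the boundary. Our purpose is to show that, for every $F$, the partial data already contain the full data. The coefficients are not determined along the way, and so we can work in the following large class.

\begin{deft}\label{adm}
Given $M\ge1$, the {\bf class of admissible operators} $\mathscr L(\Omega,M)$ consists of those $\cL$ with measurable coefficients for which
\[
M^{-1}\le a\le M,\qquad \|A\|_{L^\infty}+\|q\|_{L^\infty}\le M,\qquad \|\cL^{-1}\|_{H^{-1}\to H^1_0}\le M,
\]
and $a$ is $M$-Lipschitz on $\{x\in\Omega:\dist(x,\dO)<1/M\}$.
\end{deft}

For functions on $\dO$ we abbreviate $\|h\|=\|h\|_{H^{1/2}(\dO)}$. Given two admissible operators with DN maps $\Lambda_1,\Lambda_2$, and open sets $X,Y\subset\dO$, we put $T=\Lambda_1-\Lambda_2$ and
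\[
\|T\|_{X\to Y}=\sup\big\{|\la Th,k\ra|:\ h\in C_c^\infty(X),\ k\in C_c^\infty(Y),\ \|h\|,\|k\|\le1\big\}.
\]
Thus $\|T\|=\|T\|_{\dO\to\dO}$ is the usual operator norm. The error in the partial data is measured by a number $\delta\le1/2$ such that
\begin{equation}\label{delta}
\|T\|_{\dO\to F}\le\delta,\qquad \|T\|_{F\to\dO}\le\delta .
\end{equation}
The two norms in \eqref{delta} are equal if the potentials are real, and also if $A_1=A_2=0$. In these cases \eqref{delta} only involves Neumann measurements on $F$. For general complex potentials we require both inequalities.

\begin{thm}\label{unique}
Let $\cL_1,\cL_2\in\mathscr L(\Omega,M)$ satisfy \eqref{delta} with $\delta=0$. Then $\Lambda_1-\Lambda_2$ is the operator of multiplication by $(\Lambda_1-\Lambda_2)1$. Moreover $\Lambda_1=\Lambda_2$ in each of the cases
\begin{equation}\label{cases}
\text{\rm(a)}\quad A_j=0,\ q_j=0\ \ (j=1,2),\qquad\qquad\text{\rm(b)}\quad a_1=a_2 .
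\end{equation}
\end{thm}

The multiplication operator cannot be removed in general. If $c>0$ is smooth and $c=1$ on $\dO$, then $\cL_1=-\Delta$ and $\cL_2=-\dv(c^2\nabla\,\cdot\,)-c\Delta c$ have $\Lambda_1-\Lambda_2=\partial_\nu c$. This function may vanish on $F$ without vanishing identically.

Theorem \ref{unique} follows from the next two estimates by letting $\delta\to0$. Their constants are positive and depend only on $\Omega$, $F$ and $M$.

\begin{thm}\label{offdiag}
There are $C,c$ and $N\geq1$ with the following property. If $\cL_1,\cL_2\in\mathscr L(\Omega,M)$ satisfy \eqref{delta}, then
\[
\|\Lambda_1-\Lambda_2\|_{X\to Y}\le C\,\delta^{\,cs^N}
\]
for all $0<s\le1$ and all open sets $X,Y\subset\dO$ with $\dist(X,Y)\ge s$.
\end{thm}

\begin{thm}\label{full}
There are $C$ and $\theta$ with the following property. If $\cL_1,\cL_2\in\mathscr L(\Omega,M)$ satisfy \eqref{delta}, then for $h\in C^1(\dO)$ and $k\in H^{1/2}(\dO)$,
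\begin{equation}\label{comm}
|\la Th,k\ra-\la T1,hk\ra|\le C|\log\delta|^{-\theta}\|h\|_{C^1}\|k\| .
\end{equation}
In each of the cases \eqref{cases},
\begin{equation}\label{opnorm}
\|\Lambda_1-\Lambda_2\|\le C|\log\delta|^{-\theta}.
\end{equation}
\end{thm}

Inserting \eqref{opnorm} in a full data stability estimate would produce two logarithms. Theorem \ref{offdiag} allows us to avoid this loss.

\begin{thm}\label{pot}
Let $0<\sigma<1/2$. There are $C,\theta>0$, depending on $\Omega,F,M,\sigma$, such that
\[
\|dA_1-dA_2\|_{L^2(\Omega)}+\|q_1-q_2\|_{L^2(\Omega)}\le C|\log\delta|^{-\theta}
\]
for all $\cL_1,\cL_2\in\mathscr L(\Omega,M)$ which satisfy \eqref{delta}, $a_1=a_2=I$ and $\|A_j\|_{H^{1+\sigma}(\Omega)}+\|q_j\|_{H^\sigma(\Omega)}\le M$.
\end{thm}

The method also applies to scalar conductivities with unbounded gradient.

\begin{thm}\label{cond}
Let $p>n$ and let $\gamma_1,\gamma_2\in W^{1,p}(\Omega)$ be positive on $\overline\Omega$. If the DN maps of $-\dv(\gamma_j\nabla\,\cdot\,)$ satisfy $\Lambda_1h=\Lambda_2h$ on $F$ for all $h$, then $\gamma_1=\gamma_2$.
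\end{thm}

Let us place these statements among earlier results. Uniqueness from measurements on an illuminated face is due to Bukhgeim and Uhlmann \cite{BU} and Kenig, Sj\"ostrand and Uhlmann \cite{KSU}, and in the magnetic case to Dos Santos Ferreira, Kenig, Sj\"ostrand and Uhlmann \cite{DKSU}. The corresponding stability estimates have iterated logarithms \cite{HW,Tz,CDR}. In particular, Potenciano-Machado, Ruiz and Tzou \cite{PRT}, whose paper is our starting point, obtain two logarithms for $dA$ and three for $q$. For real potentials, Theorem \ref{pot} has one logarithm for both and removes the condition on $F$. One logarithm is the rate known for full data \cite{Tz,CP}, and it cannot be improved except in the exponent \cite{Ma}.

When the coefficients \emph{agree near the boundary}, the passage from partial to full data is well understood. See \cite{AU} for uniqueness, \cite{AK,RS} for stability, and \cite{DEHKN} for smooth metrics. For planar scalar conductivities, Harrach \cite{Ha} recovers the full DN map from a local one without this hypothesis.

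In 2026 the uniqueness problem was solved for \emph{smooth} metrics, with inputs and measurements on one arbitrary patch \cite{O1}. The result was extended in \cite{CFKU} to smooth magnetic Schr\"odinger operators, and to bounded $q$ when the smooth metric and magnetic potential are known; see also \cite{FK}. Those theorems use fewer inputs than ours, but they are qualitative and do not cover Lipschitz metrics. Theorem \ref{unique} cannot be obtained by first identifying the operator, since in the class $\mathscr L(\Omega,M)$ even full data do not determine a scalar conductivity \cite{O2}.

We make no claim about Dirichlet data restricted to $F$, about the optimal exponents, or about uniqueness for Lipschitz metrics. For the last question, Theorem \ref{unique} shows that the partial and the full data problems are equivalent.

The proof of Theorem \ref{offdiag} rests on a unique continuation property of $Th$ along the boundary. Suppose that $Th$ vanishes on a boundary ball away from the support of $h$. Near that ball we approximate $u_1^h$, with error $t$, by a solution $u_1^f$ whose datum is supported in $F$ and has norm $O(t^{-m})$. Since $Tf=0$, the solution $u_2^{h-f}$ of the \emph{second} equation has Neumann data $-Th+O(t)$ there. Its Cauchy data on the ball are therefore $O(t)$. Very near the ball, the H\"older exponent of the Cauchy problem is so close to one that it beats the cost $t^{-m}$. Hence $Th$ vanishes on a larger ball. The argument is scale invariant, so that it can be repeated on dyadic scales down to the diagonal.

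Approximation with polynomial cost, proved by duality, is taken from R\"uland and Salo \cite{RS}. Playing a rate of approximation against a rate of growth is Bernstein's classical approach to separate analyticity. A balance of this kind also underlies the continuation of mixed Green kernels in \cite{O1,CFKU}. Near the diagonal we freeze the coefficients, as is usual in boundary determination \cite{SU}.

Sections \ref{s:prop} and \ref{s:runge} contain the estimates for the Cauchy problem and for Runge approximation. Theorem \ref{offdiag} is proved in Section \ref{s:off}, Theorems \ref{full} and \ref{cond} in Section \ref{s:full}, and Theorem \ref{pot} in Section \ref{s:pot}. The Appendix derives the form of the three balls inequality that we use. We write $x\lesssim y$ for $x\le Cy$, where $C$ depends only on $\Omega,F,M$ and on the parameters $K$, $\sigma$, $p$ when these are present.

\section{Propagation of smallness near the boundary}\label{s:prop}

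Write $\Omega(y,r)=\Omega\cap B(y,r)$ and $\Gamma(y,r)=\dO\cap B(y,r)$. We measure solutions by
\[
|u|_S=\|\nabla u\|_{L^2(S\cap\Omega)}+\|u\|_{L^{2n/(n-2)}(S\cap\Omega)},
\]
whose two terms scale in the same way. For a distribution $g$ on an open set $Y\subset\dO$, let $\|g\|_Y$ be the supremum of $|\la g,k\ra|$ over $k\in C^\infty_c(Y)$ with $\|k\|\le1$. If $\cL u=0$ near a part of the boundary, its Neumann data there are $\la\partial u,k\ra=\cE(u,\tilde k)$.

Let $\chi$ be supported in a ball of radius $r\le1$, with $|\chi|+r|\nabla\chi|\lesssim1$. Then $\|\nabla\chi\|_{L^n}\lesssim1$, and therefore
\begin{equation}\label{cut}
|\chi u|_\Omega\lesssim|u|_\Omega,\qquad\|\chi h\|\lesssim\|h\|,
\end{equation}
uniformly in $r$. In particular each $k\in C_c^\infty(\Gamma(y,r))$ has an extension supported in $B(y,2r)$ with $|\tilde k|_\Omega\lesssim\|k\|$. It follows that
\begin{equation}\label{neu}
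\|\partial u\|_{\Gamma(y,r)}\lesssim|u|_{\Omega(y,2r)}\qquad\text{if }\cL u=0\text{ in }\Omega(y,2r).
\end{equation}

We fix a small $r_0=r_0(\Omega,M)<1/(20M)$. Since $\dO$ is smooth, connected and of dimension at least two, the following hold for $y\in\dO$ and $r\le r_0$.
\begin{itemize}
\item[(G1)] The sets $\overline{\Omega(y,r)}$, $\ \overline\Omega\cap\{5r\le|x-y|\le6r\}$, $\ \dO\cap\{10r\le|x-y|\le20r\}$ and $\dO\setminus B(y,10r)$ are connected.
\item[(G2)] If $x\in\overline{\Gamma(y,r)}$ and $\rho\le r$, then $\Gamma(y,r)\cap B(x,\rho)$ contains some $\Gamma(z,\rho/4)$ with $z\in\dO$.
\item[(G3)] For $0<\kappa\le1$, each point of $\Gamma(y,(1+\kappa)r)$ lies within $2\kappa r$ of $\overline{\Gamma(y,r)}$.
\end{itemize}
We also use the following fact, which is seen by taking a maximal separated subset. In a connected set of diameter at most $Kr$, any two points are joined by a chain of at most $C(n,K,\kappa)$ points of the set, with steps of length at most $\kappa r$.

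The estimates of this section are of a standard type; compare \cite{ARRV}. We include the proofs because we need uniformity in the scale. They apply to every $\cL\in\mathscr L(\Omega,M)$, and hence also to $\cL^t$.

\begin{lem}\label{3ball}
There are $K_0\ge6$ and $\alpha\in(0,1)$ with the following property. Let $x\in\overline\Omega$, $\dist(x,\dO)\le10r_0$ and $K_0\rho\le r_0$. If $u\in H^1(\Omega(x,K_0\rho))$ solves $\cL u=0$ and vanishes on $\Gamma(x,K_0\rho)$, then
\[
\|u\|_{L^2(\Omega(x,3\rho))}\lesssim\|u\|_{L^2(\Omega(x,\rho))}^\alpha\|u\|_{L^2(\Omega(x,K_0\rho))}^{1-\alpha}.
\]
\end{lem}

\begin{proof}
If $\dist(x,\dO)\ge6\rho$, this is Proposition \ref{A3} after a dilation. Otherwise we reflect, as in \cite{AE}. Flatten the boundary by smooth coordinates $(x',t)$, $t\ge0$. Let $Z^i=a^{in}/a^{nn}$ at $t=0$, $i<n$, and let $Z_t$ be the mollification of this Lipschitz field at scale $t$. The map $(x',t)\mapsto(x'-tZ_t(x'),t)$ is $C^{1,1}$ and bi-Lipschitz near $t=0$, with uniform bounds. In the new coordinates the principal coefficients are still Lipschitz, and $a^{in}=0$ at $t=0$ for $i<n$.

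Extend these entries oddly and the other entries evenly. The odd extension of $u$ then solves an equation of the type in Proposition \ref{A3}. Let $L$ be the bi-Lipschitz constant of the total change of variables. The set $\Omega(x,\rho)$ contains a ball of radius $\rho/4$. Apply Proposition \ref{A3} around the image of its centre, with radii $\rho/(4L)$, $4L\rho$ and $8L\rho$. This gives the claim with $K_0=8L^2+1$.
\end{proof}

\begin{prop}\label{cauchy}
For each $K\ge1$ there is $\mu=\mu(K)\in(0,1)$ with the following property. Let $r\le r_0$. Let $S\subset\overline\Omega$ be a connected set of diameter at most $Kr$, lying within $10r$ of $\dO$ and containing a point $z\in\dO$. Let $U$ be the open $r$-neighbourhood of $S$. If $u\in H^1(U\cap\Omega)$ solves $\cL u=0$ and vanishes on $U\cap\dO$, then
\[
|u|_S\lesssim\|\partial u\|_{\Gamma(z,r)}^{\mu}\,|u|_U^{1-\mu}.
\]
\end{prop}

\begin{proof}
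We may assume that $|u|_U=1$ and that $\eps=\|\partial u\|_{\Gamma(z,r)}\le1$. Put $\rho=r/K_0$. By H\"older's inequality, $\|u\|_{L^2(\Omega(x,r))}\lesssim\rho$ for $x\in S$.

Extend $a$ to $B=B(z,5\rho)$ as a Lipschitz elliptic matrix, and extend $A$, $q$ and $u$ by zero. Then $u\in H^1(B)$, and $\cL u$ is the functional $\phi\mapsto\la\partial u,\phi|_{\dO}\ra$. It is bounded by $C\eps\|\nabla\phi\|_{L^2}$ on $H_0^1(B)$. The form is coercive on $H^1_0(B)$ when $r_0$ is small. Thus there is $v\in H_0^1(B)$ with $\cL v=\cL u$ and $\|v\|_{L^2}\lesssim\rho\eps$.

The solution $u-v$ equals $-v$ on the exterior ball of radius $\rho$ tangent to $\dO$ at $z$. We use Proposition \ref{A3} on this ball and the concentric ones of radii $2\rho$ and $4\rho$. The result is
\[
\|u\|_{L^2(\Omega(z,\rho))}\lesssim\rho\,\eps^{\alpha'}
\]
for some $\alpha'>0$. Now apply Lemma \ref{3ball} along chains in $S$ with steps at most $2\rho$. We find $\|u\|_{L^2(\Omega(x,3\rho))}\lesssim\rho\,\eps^\mu$ for all $x\in S$. The inequalities of Caccioppoli and Sobolev give $|u|_{\Omega(x,\rho)}\lesssim\eps^\mu$, and boundedly many balls $B(x,\rho)$ cover $S$.
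\end{proof}

\section{Runge approximation up to the boundary}\label{s:runge}

The next result is a boundary version, uniform in the scale, of the approximation theorem with polynomial cost in \cite{RS}.

\begin{prop}\label{runge}
For each $K\ge10$ there is $m=m(K)>0$ with the following property. Let $\cL\in\mathscr L(\Omega,M)$ and $r\le r_0$, and let $y,z\in\dO$ satisfy $10r\le|y-z|\le Kr$. Suppose that $\|h\|\le1$ and $h=0$ on $\Gamma(y,8r)$. Then for each $t\in(0,1]$ there is $f\in C_c^\infty(\Gamma(z,r))$ with
\[
|u^h-u^f|_{\Omega(y,4r)}\le t,\qquad\|f\|\lesssim t^{-m}.
\]
\end{prop}

\begin{proof}
Let $\ell$ be a bounded functional on $H^1(\Omega(y,4r))$, equipped with the norm $|\cdot|_{\Omega(y,4r)}$. Define $w\in H^1_0(\Omega)$ by $\cE(\phi,w)=\ell(\phi)$ for all $\phi\in H_0^1(\Omega)$. Then $|w|_\Omega\lesssim\|\ell\|$, and $\cL^tw=0$ outside $\overline{B(y,4r)}$. Denote by $\partial w$ its Neumann data for $\cL^t$.

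For $f\in C_c^\infty(\Gamma(z,r))$ choose an extension $\tilde f$ supported in $B(z,2r)$. Since $\cE(u^f,w)=0$,
\begin{equation}\label{dual}
\ell(u^f)=\ell(u^f-\tilde f)=\cE(u^f-\tilde f,w)=-\la\partial w,f\ra .
\end{equation}

Next take $\chi\in C_c^\infty(B(y,6r))$ with $\chi=1$ on $B(y,5r)$ and $|\nabla\chi|\lesssim1/r$. Write $u=u^h$. Both $\chi u$ and $\chi w$ belong to $H_0^1(\Omega)$, so
\[
\ell(u)=\cE(\chi u,w)-\cE(u,\chi w)=\int_\Omega a\nabla\chi\cdot(u\nabla w-w\nabla u)-2(W\cdot\nabla\chi)\,uw\,dx.
\]
Hence $|\ell(u)|\lesssim|w|_{S_0}$, where $S_0=\overline\Omega\cap\{5r\le|x-y|\le6r\}$.

Follow a shortest path in $\dO$ from $z$ towards $y$ until it first meets $S_0$. Let $S$ be the union of this arc and $S_0$. It is connected, its diameter is $O(Kr)$, and its $r$-neighbourhood avoids $\overline{B(y,4r)}$. Proposition \ref{cauchy} and Young's inequality give
\[
|\ell(u)|\le C\|\partial w\|_{\Gamma(z,r)}^\mu\|\ell\|^{1-\mu}\le\frac t2\|\ell\|+C't^{-m}\|\partial w\|_{\Gamma(z,r)},\qquad m=\frac{1-\mu}\mu .
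\]
By \eqref{dual}, the right side is the supremum of $|\ell|$ on the convex balanced set
\[
\big\{u^f+g:\ f\in C_c^\infty(\Gamma(z,r)),\ \|f\|\le C't^{-m},\ |g|_{\Omega(y,4r)}\le t/2\big\}.
\]
By the Hahn--Banach theorem, $u$ lies in the closure of this set.
\end{proof}

\section{Stability estimate away from the diagonal}\label{s:off}

From now on $\cL_1,\cL_2\in\mathscr L(\Omega,M)$, and $u_j^h$ denotes the solution for $\cL_j$. Note that $\|T\|\lesssim1$.

\subsection{Enlarging the measurement set}

The following lemma is the main step of the paper.

\begin{lem}\label{grow}
For each $K\ge10$ there are $\kappa,\vartheta\in(0,1)$ with the following property. Let $r\le r_0$, and let $y,z\in\dO$ satisfy $10r\le|y-z|\le Kr$. Let $X\subset\dO$ be open and disjoint from $B(y,8r)$. If $\eps>0$ and
\[
\|T\|_{X\to\Gamma(y,r)}\le\eps,\qquad\|T\|_{\Gamma(z,r)\to\Gamma(y,2r)}\le\eps,
\]
then $\|T\|_{X\to\Gamma(y,(1+\kappa)r)}\lesssim\eps^\vartheta$.
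\end{lem}

\begin{proof}
We may assume $\eps\le1$. Let $h\in C_c^\infty(X)$ with $\|h\|\le1$. Apply Proposition \ref{runge} to $\cL_1$ with $t=\eps^{1/(m+1)}$, and let $f$ be the resulting datum. By \eqref{neu} and the second hypothesis,
\[
\|\Lambda_1(h-f)\|_{\Gamma(y,2r)}\lesssim t,\qquad\|Tf\|_{\Gamma(y,2r)}\lesssim\eps t^{-m}=t.
\]
Consider $v=u_2^{h-f}$. It vanishes on $\Gamma(y,8r)$ and satisfies $|v|_\Omega\lesssim t^{-m}$. Its Neumann data are
\[
\partial v=\Lambda_2(h-f)=\Lambda_1(h-f)+Tf-Th.
\]
Therefore
\begin{equation}\label{key}
\|\partial v+Th\|_{\Gamma(y,2r)}\lesssim t .
\end{equation}
Together with the first hypothesis, this gives $\|\partial v\|_{\Gamma(y,r)}\lesssim t$.

Fix $x\in\overline{\Gamma(y,r)}$ and $\rho\le r$. By (G2) we can apply Proposition \ref{cauchy} to $\cL_2$, with $S=\overline{\Omega(x,\rho)}$, radius $\rho/4$ and $K=8$. With $\mu_0=\mu(8)$ we obtain
\[
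|v|_{\Omega(x,\rho)}\le C\,t^{\mu_0}\,|v|_{\Omega(x,2\rho)}^{1-\mu_0}.
\]
In other words, the numbers $b_j=t^{-1}|v|_{\Omega(x,2^{1-j}r)}$ satisfy
\[
b_{j+1}\le Cb_j^{1-\mu_0},\qquad b_0\lesssim t^{-m-1}.
\]
Choose $J\ge1$ so that $(m+1)(1-\mu_0)^J\le1/2$, and define $\kappa$ by $8\kappa=2^{1-J}$. Then $b_J\lesssim t^{-1/2}$, that is, $|v|_{\Omega(x,8\kappa r)}\lesssim t^{1/2}$. From \eqref{neu} and \eqref{key} we conclude that
\[
\|Th\|_{\Gamma(x,4\kappa r)}\lesssim t^{1/2}\qquad\text{for every }x\in\overline{\Gamma(y,r)}.
\]
By (G3), boundedly many of the balls $B(x,3\kappa r)$ cover $\Gamma(y,(1+\kappa)r)$. A partition of unity and \eqref{cut} finish the proof, with $\vartheta=1/(2m+2)$.
\end{proof}

\begin{rem}
The continuation is constructive. Consider a single operator, and let $f_t\in C_c^\infty(\Gamma(z,r))$ be any functions with $\|f_t\|\lesssim t^{-m}$ and $\|\Lambda f_t-\Lambda h\|_{\Gamma(y,r)}\lesssim t$. They exist by Proposition \ref{runge}, and finding them is a least squares problem in known data. The argument above shows that $\Lambda f_t\to\Lambda h$ on $\Gamma(y,(1+\kappa)r)$ as $t\to0$.
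\end{rem}

\begin{prop}\label{move}
For each $K\ge10$ there is $\vartheta\in(0,1)$ with the following property. Let $r\le r_0$, $\eps>0$ and $x\in\dO$. Let $S\subset\dO\setminus B(x,10r)$ be connected, of diameter at most $Kr$. Assume that:
\begin{itemize}
\item[(i)] $\|T\|_{\Gamma(x,r)\to\Gamma(y_0,r)}\le\eps$ for some $y_0\in S$;
\item[(ii)] for each $y\in S$ there is $z\in\dO$ such that $10r\le|y-z|\le Kr$ and $\|T\|_{\Gamma(z,r)\to\Gamma(y,2r)}\le\eps$.
\end{itemize}
Then $\|T\|_{\Gamma(x,r)\to\Gamma(y,r)}\lesssim\eps^\vartheta$ for all $y\in S$.
\end{prop}

\begin{proof}
If $|y'-y|\le\kappa r$, then $\Gamma(y',r)\subset\Gamma(y,(1+\kappa)r)$. Apply Lemma \ref{grow}, with $X=\Gamma(x,r)$, along a chain of bounded length in $S$ which starts at $y_0$.
\end{proof}

\subsection{Proof of Theorem \ref{offdiag}}

Set
\[
e(r)=\sup\big\{\|T\|_{\Gamma(x,r)\to\Gamma(y,r)}:\ x,y\in\dO,\ |x-y|\ge10r\big\}.
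\]

\noindent\textit{The first scale.} Choose $r_1\le r_0$ and $z_1,z_2\in F$ with $\Gamma(z_i,r_1)\subset F$ and $|z_1-z_2|\ge20r_1$. Every point of $\dO$ is at distance at least $10r_1$ from one of the $z_i$. Given $x$, use Proposition \ref{move} with $r=r_1$, $S=\dO\setminus B(x,10r_1)$ and $K=\operatorname{diam}(\Omega)/r_1$. The points $y_0$ and $z$ are chosen in $\{z_1,z_2\}$. Conditions (i) and (ii) follow from the first and the second inequality in \eqref{delta}, respectively. Hence $e(r_1)\lesssim\delta^{\vartheta_1}$ for some $\vartheta_1>0$.

\medskip
\noindent\textit{Halving the scale.} We claim that
\begin{equation}\label{half}
e(r)\le C\,e(2r)^\vartheta,\qquad 2r\le r_1,
\end{equation}
with $C\ge1$ and $\vartheta\in(0,1)$ independent of $r$. Pairs with $|x-y|\ge20r$ are controlled by $e(2r)$ directly. For the remaining pairs we use Proposition \ref{move} with $K=40$, with any $\eps>e(2r)$, and with
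\[
S=\{y\in\dO:10r\le|y-x|\le20r\}.
\]
Here we take $y_0$ at distance $20r$ from $x$, and $z$ at distance $20r$ from $y$. Both conditions hold by the definition of $e(2r)$, and \eqref{half} follows.

\medskip
\noindent\textit{Conclusion.} Iteration gives $e(2^{-j}r_1)\le C^{1/(1-\vartheta)}e(r_1)^{\vartheta^j}$. Thus $e(r)\lesssim\delta^{cr^{N_0}}$ for $r=2^{-j}r_1$, where $N_0=\log_2(1/\vartheta)$. Take the largest such $r$ with $12r\le s$, and a partition of unity subordinate to $O(r^{1-n})$ sets $\Gamma(x_i,r)$. If one of these sets meets $X$ and another meets $Y$, their centres are at least $10r$ apart. By \eqref{cut},
\[
\|T\|_{X\to Y}\lesssim s^{2-2n}\exp(-cs^{N_0}|\log\delta|).
\]
If $s^{N_0+1}|\log\delta|\ge1$, half of the exponent absorbs the factor $s^{2-2n}$. Otherwise we use $\|T\|\lesssim1$. This proves the theorem with $N=N_0+1$. \qed

\section{Stability estimate for the full DN map}\label{s:full}

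In proving Theorem \ref{full} we may assume that $\delta$ is positive and small. Put
\[
s_*=|\log\delta|^{-1/(2N)}.
\]
If $\dist(X,Y)\gtrsim s_*$, Theorem \ref{offdiag} gives $\|T\|_{X\to Y}\lesssim\exp(-cs_*^{-N})$. This is smaller than every power of $s_*$, and we call such contributions negligible.

\subsection{Freezing the coefficients}

\begin{lem}\label{local}
Let $\beta=1/(n+1)$. There is $s_0>0$ such that
\[
\|T\|_{\Gamma(x,3s)\to\Gamma(x,3s)}\lesssim s^\beta\qquad\text{for }x\in\dO,\ s_*\le s\le s_0 .
\]
\end{lem}

\begin{proof}
Use smooth coordinates $y$, centred at $x$, which flatten the boundary. The forms keep the second expression in \eqref{form}, with a new Lipschitz matrix $a$. Fix one of the two operators. Let $\cE^0$ be the form of $-\dv(a(0)\nabla\,\cdot\,)$ in the half space, and let $\Lambda^0$ be its DN map.

Let $h$ and $k$ be supported in $\{|y|\lesssim s\}$, and let $U$ be the decaying solution of the frozen equation with trace $h$. Sobolev's inequality gives $\|h\|_{L^1}\lesssim s^{n/2}\|h\|$. By the Poisson formula, $|U|+|y||\nabla U|\lesssim|y|^{1-n}\|h\|_{L^1}$ for $|y|\ge Cs$. Combining this with the energy bound in $|y|\le Cs$, we get
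\[
\|U\|_{L^2}+\big\||y|\nabla U\big\|_{L^2}\lesssim s\|h\|.
\]
Let $\chi$ be a fixed cutoff in the chart, equal to one near $0$. We have $|a(y)-a(0)|\lesssim|y|$ and Hardy's inequality $\|\chi\phi/|y|\|_{L^2}\lesssim|\phi|_\Omega$. It follows that
\[
|\cE(\chi U,\phi)-\cE^0(U,\chi\phi)|\lesssim s\|h\|\,|\phi|_\Omega,\qquad\phi\in H^1(\Omega).
\]
Taking $\phi\in H_0^1(\Omega)$ shows that $|u^h-\chi U|_\Omega\lesssim s\|h\|$. Taking $\phi=\tilde k$ then gives
\begin{equation}\label{freeze}
|\la\Lambda h,k\ra-\la\Lambda^0h,k\ra|\lesssim s\|h\|\|k\|.
\end{equation}

The operator $\Lambda^0$ is the Fourier multiplier $(Q\xi\cdot\xi)^{1/2}$ on $\R^{n-1}$, where $Q^{il}=a^{nn}a^{il}-a^{in}a^{ln}$ at $0$. Away from the origin its convolution kernel is
\[
-c_n(Pz\cdot z)^{-n/2},\qquad P=(\det Q)^{1/n}Q^{-1},\quad c_n>0.
\]
Conversely $Q=(\det P)^{-1}P^{-1}$. These matrices range over a compact set of positive matrices.

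Let $\omega\in\R^{n-1}$ be a unit vector. Take for $h$ and $k$ standard bumps of integral one and radius $\rho s_*$, centred at $0$ and $s_*\omega$, with $\rho=s_*^{\beta}$. Then $\|h\|\|k\|\lesssim(\rho s_*)^{-n}$ and $\la Th,k\ra$ is negligible. Using \eqref{freeze} for both operators and multiplying by $s_*^n$, we find
\[
\big|(P_1\omega\cdot\omega)^{-n/2}-(P_2\omega\cdot\omega)^{-n/2}\big|\lesssim\rho+s_*\rho^{-n}\lesssim s_*^\beta .
\]
Hence $|Q_1-Q_2|\lesssim s_*^\beta$. The lemma follows from this and \eqref{freeze}.
\end{proof}

\subsection{Summing along the diagonal}\label{sum}

For $s_*\le s\le s_0$ choose a partition of unity $(\chi_i)$ subordinate to $O(s^{1-n})$ sets $\Gamma(x_i,s)$ with $s/2$-separated centres. Choose also $\tilde\chi_i\in C_c^\infty(\Gamma(x_i,3s))$ equal to one on $\Gamma(x_i,2s)$. All these functions have gradients $O(1/s)$. Interpolation between $L^2$ and $H^1$ gives
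\begin{equation}\label{sq}
\sum_i\big(\|\chi_ik\|^2+\|\tilde\chi_ik\|^2\big)\lesssim\|k\|^2+s^{-1}\|k\|^2_{L^2}.
\end{equation}

\begin{proof}[Proof of \eqref{comm}]
Take $s=s_*$ and $\|h\|_{C^1}=\|k\|=1$. With $h_i=h-h(x_i)$,
\[
\la Th,k\ra-\la T1,hk\ra=\sum_i\big(\la Th_i,\chi_ik\ra-\la T1,h_i\chi_ik\ra\big).
\]
Up to negligible errors, we can replace the inputs $h_i$ and $1$ by $\tilde\chi_ih_i$ and $\tilde\chi_i$. We have
\[
\|\tilde\chi_ih_i\|\lesssim s^{n/2},\qquad\|\tilde\chi_i\|\lesssim s^{n/2-1},\qquad\|h_i\chi_ik\|\lesssim s\|\chi_ik\|.
\]
By Lemma \ref{local} the resulting sum is $O(s^{\beta+n/2}\sum_i\|\chi_ik\|)$. The Cauchy--Schwarz inequality and \eqref{sq} give $\sum_i\|\chi_ik\|\lesssim s^{-n/2}$. We have proved
\begin{equation}\label{comm2}
|\la Th,k\ra-\la T1,hk\ra|\lesssim s_*^\beta\,\|h\|_{C^1}\|k\|,
\end{equation}
which is \eqref{comm}.
\end{proof}

The hypotheses are invariant under transposition, so \eqref{comm2} also holds for $T^t$. In the same way, Lemma \ref{local} and \eqref{sq} yield
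\begin{equation}\label{hh}
|\la Th,k\ra|\lesssim s^\beta\big(\|h\|+s^{-1/2}\|h\|_{L^2}\big)\big(\|k\|+s^{-1/2}\|k\|_{L^2}\big).
\end{equation}
Let $\Pi_R$ be the spectral projection of the boundary Laplacian onto frequencies at most $R$, so that $\|\Pi_Rh\|_{C^1}\lesssim R^n\|h\|$. Write
\[
\la Th,k\ra=\la T\Pi_Rh,k\ra+\la T(1-\Pi_R)h,\Pi_Rk\ra+\la T(1-\Pi_R)h,(1-\Pi_R)k\ra .
\]
We estimate the first two terms by \eqref{comm2} and the last by \eqref{hh} with $s=1/R$. For $s_0^{-1}\le R\le s_*^{-1}$ this gives
\begin{equation}\label{red}
\|T\|\lesssim R^{-\beta}+R^n\big(s_*^\beta+\|T1\|_{H^{-1/2}}+\|T^t1\|_{H^{-1/2}}\big).
\end{equation}
In case (a) of \eqref{cases} we have $T1=T^t1=0$. Then \eqref{opnorm} follows by choosing $R$ to be a small power of $1/s_*$.

\subsection{Removing the multiplication operator}

Assume now that $a_1=a_2=a$. By \eqref{red} and transposition, it suffices to bound $\|T1\|_{H^{-1/2}}$ by a positive power of $s_*$.

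Let $w_h$ solve $\dv(a\nabla w_h)=0$ with trace $h$, and let $d=\dist(\cdot,\dO)$. Then
\begin{equation}\label{harm}
\|w_h\|_{L^2}+\|d\,\nabla w_h\|_{L^2}\lesssim\|h\|_{H^{-1/2}}.
\end{equation}
Indeed, a function $\phi\in H_0^1(\Omega)$ with $\dv(a\nabla\phi)\in L^2$ is in $H^2$ near $\dO$. Its conormal derivative thus lies in $H^{1/2}$, and the first bound follows by duality. The second is Caccioppoli's inequality.

Let $u=u_1^h$, and let $v$ solve $\cL_2^tv=0$ with trace $k$. With $W=W_1-W_2$ and $V=V_1-V_2$, we have the usual identity
\begin{equation}\label{ales}
\la Th,k\ra=\int_\Omega W\cdot(u\nabla v-v\nabla u)+Vuv\,dx .
\end{equation}
Recall Hardy's inequality $\|\phi/d\|_{L^2}\lesssim\|\nabla\phi\|_{L^2}$ on $H_0^1(\Omega)$. Together with \eqref{harm} it shows that $\|\cL_1w_h\|_{H^{-1}}\lesssim\|h\|_{H^{-1/2}}$. Therefore $\|u-w_h\|_{H^1}\lesssim\|h\|_{H^{-1/2}}$, and likewise $\|v-w_k\|_{H^1}\lesssim\|k\|_{H^{-1/2}}$. Using the same two inequalities in \eqref{ales}, we obtain
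\begin{equation}\label{anti}
\la Th,k\ra=\int_\Omega W\cdot(w_h\nabla w_k-w_k\nabla w_h)\,dx+O\big(\|h\|_{H^{-1/2}}\|k\|_{H^{-1/2}}\big).
\end{equation}

The integral in \eqref{anti} is antisymmetric in $h$ and $k$. Let $\phi\in C^1(\dO)$ be supported in a fixed compact part of a chart, and let $\chi$ be a cutoff in the chart equal to one there. For $\lambda\ge1$ take $h=\chi e^{i\lambda y_1}$ and $k=\phi e^{-i\lambda y_1}$, so that $hk=\phi$. By \eqref{anti},
\[
|\la Th,k\ra+\la Tk,h\ra|\lesssim\lambda^{-1}\|\phi\|_{C^1}.
\]
By \eqref{comm2}, each of the two terms equals $\la T1,\phi\ra+O(s_*^\beta\lambda^2\|\phi\|_{C^1})$. With $\lambda=s_*^{-\beta/3}$ and a partition of unity, we conclude that
\[
|\la T1,\phi\ra|\lesssim s_*^{\beta/3}\|\phi\|_{C^1}\qquad\text{for all }\phi\in C^1(\dO).
\]

For high frequencies we take $h=1$ in \eqref{anti}. Splitting $\int|\nabla w_k|$ at $d=1/R$ and using \eqref{harm}, we get
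\[
|\la T1,k\ra|\lesssim R^{-1/2}\|k\|+R^{1/2}\|k\|_{H^{-1/2}}.
\]
Apply the last two estimates to $\Pi_Rk$ and $(1-\Pi_R)k$, respectively. The outcome is $\|T1\|_{H^{-1/2}}\lesssim R^ns_*^{\beta/3}+R^{-1/2}$. Choosing $R$ to be a small power of $1/s_*$ completes the proof of Theorem \ref{full}. \qed

\subsection{Proof of Theorem \ref{cond}}

We use two known results. The first is the three balls inequality of Malinnikova and Vessella \cite{MV}. It gives the conclusion of Proposition \ref{A3} for equations $\dv(g\nabla u)=Z\cdot\nabla u$, where $g$ is Lipschitz and elliptic and $Z$ is a real field with a bound in $L^p$, $p>n$. The second is uniqueness with full data \cite{Vis}: in a bounded Lipschitz domain, the boundary energies determine a scalar conductivity with $\nabla\log\gamma\in L^n$.

In the proof of Theorem \ref{full}, case (a), the Lipschitz continuity of $a$ was used in two places.

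The first is in the applications of Proposition \ref{A3} in Section \ref{s:prop}. For $a=\gamma I$, we reflect in coordinates adapted to the matrix $I$, and we extend $\log\gamma$ across $\dO$ in $W^{1,p}$. All the equations that occur then have the form $\dv(\tilde\gamma g\nabla u)=0$, with $g$ Lipschitz and $\log\tilde\gamma\in W^{1,p}$. They are covered by \cite{MV} with $Z=-g\nabla\log\tilde\gamma$. Since $p>n$, the $L^p$ norm of $Z$ stays bounded when a small ball is dilated to unit size.

The second is \eqref{freeze}. As $\gamma$ is H\"older continuous, the same proof gives the error $s^{1-n/p}$. Lemma \ref{local} then holds with $\beta=(1-n/p)/(n+1)$.

The DN maps are symmetric, so \eqref{delta} holds with $\delta=0$. Hence $\Lambda_1=\Lambda_2$, and $\gamma_1=\gamma_2$ by \cite{Vis}. \qed

\section{Stability estimates for the magnetic and electric potentials}\label{s:pot}

Here we prove Theorem \ref{pot}. Once Lemma \ref{weight} is available, the argument follows the scheme used for full data in \cite{Tz,KU,CP}.

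\subsection{The DN maps with exponential weights}

\begin{lem}\label{weight}
Assume $a_1=a_2$. There is $\theta_1>0$ such that, for small $\delta$ and $\tau=|\log\delta|^{\theta_1}$,
\[
|\la T(e^{\varphi}h),e^{-\varphi}k\ra|\lesssim\tau^{-3}\|h\|\|k\|
\]
for every real linear function $\varphi$ with $|\nabla\varphi|\le\tau$.
\end{lem}

\begin{proof}
Let $\|h\|=\|k\|=1$, and use the cutoffs of Section \ref{sum} with $s=1/\tau$. By \eqref{cut},
\[
|\la T(e^\varphi\tilde\chi_ih),e^{-\varphi}\chi_ik\ra|=|\la T(e^{\varphi-\varphi(x_i)}\tilde\chi_ih),e^{\varphi(x_i)-\varphi}\chi_ik\ra|\lesssim\|T\|.
\]
The terms with $1-\tilde\chi_i$ in place of $\tilde\chi_i$ are bounded by Theorem \ref{offdiag}. By \eqref{opnorm}, the total is at most a constant times
\[
\tau^{n-1}|\log\delta|^{-\theta}+\exp\big(C\tau-c\tau^{-N}|\log\delta|\big).
\]
It suffices to choose $\theta_1$ with $(n+2)\theta_1\le\theta$ and $(2N+2)\theta_1\le1$.
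\end{proof}

\subsection{Complex geometric optics solutions}

Extend $A_j$ and $q_j$ by zero. As $\sigma<1/2$, the extensions are bounded in $L^\infty\cap H^\sigma(\R^n)$. Put $A=A_1-A_2$ and $q=q_1-q_2$.

Let $\|w\|_{H^1_{scl}}=\|w\|_{L^2(\Omega)}+\lambda^{-1}\|\nabla w\|_{L^2(\Omega)}$, and let $H^{-1}_{scl}$ be $H^{-1}(\Omega)$ with the dual norm. We use \cite[Proposition 2.3]{KU}, in which the constants depend only on $\Omega$ and the $L^\infty$ bounds of the potentials. It states that for $a=I$, a unit vector $\omega$, large $\lambda$ and $g\in H^{-1}(\Omega)$, the equation $e^{-\lambda\omega\cdot x}\cL(e^{\lambda\omega\cdot x}w)=g$ has a solution with
\begin{equation}\label{solv}
\|w\|_{H^1_{scl}}\lesssim\lambda^{-1}\|g\|_{H^{-1}_{scl}}.
\end{equation}

Let $\lambda\le\tau$ be large and let $|\xi|\le\lambda^{1/3}$. Take orthonormal vectors $\omega_1,\omega_2\perp\xi$, and set $\zeta_0=\omega_1+i\omega_2$ and
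\[
\zeta_{1,2}=\pm\big(\lambda\omega_1+i(\lambda^2-|\xi|^2/4)^{1/2}\omega_2\big)-i\xi/2 .
\]
Then $\zeta_j\cdot\zeta_j=0$ and $\zeta_{1,2}=\pm\lambda\zeta_0+O(|\xi|)$. Let $A_j^\eps$ be the mollification of $A_j$ at scale $\eps=\lambda^{-1/3}$, so that $\|A_j-A_j^\eps\|_{L^2}\lesssim\eps^\sigma$.

Let $\mathcal C$ be the inverse of $\zeta_0\cdot\nabla$ given by the Cauchy transform in the planes parallel to $\omega_1,\omega_2$. On functions supported in a fixed ball it is bounded from $L^\infty$ to $L^\infty$ and from $L^2$ to $L^2(\Omega)$. Define
\[
\Phi_1=-i\,\mathcal C(\zeta_0\cdot A_1^\eps),\qquad\Phi_2=i\,\mathcal C(\zeta_0\cdot A_2^\eps),\qquad\Phi=\Phi_1+\Phi_2 .
\]
Derivatives of $\Phi_j$ of order $l$ are $O(\eps^{-l})$. Since $\zeta_0\cdot(\nabla\Phi_1+iA_1^\eps)=0$, splitting $A_1=A_1^\eps+(A_1-A_1^\eps)$ gives
\[
\|e^{-\zeta_1\cdot x}\cL_1(e^{\zeta_1\cdot x+\Phi_1})\|_{H^{-1}_{scl}}\lesssim\eps^{-2}+|\xi|\eps^{-1}+\lambda\eps^\sigma .
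\]
The same holds for $\cL_2^t$, $\zeta_2$ and $\Phi_2$. By \eqref{solv} there are solutions of $\cL_1u=0$ and $\cL_2^tv=0$ of the form
\[
u=e^{\zeta_1\cdot x}(e^{\Phi_1}+w_1),\qquad v=e^{\zeta_2\cdot x}(e^{\Phi_2}+w_2),\qquad\|w_j\|_{H^1_{scl}}\lesssim\lambda^{-\sigma/3}.
\]
The functions $e^{-\lambda\omega_1\cdot x}u$ and $e^{\lambda\omega_1\cdot x}v$ have $H^1$ norm $O(\lambda)$. Lemma \ref{weight} therefore gives
\begin{equation}\label{small}
|\la Tu,v\ra|\lesssim\tau^{-1}.
\end{equation}

\subsection{The magnetic field}

Take $\lambda=\tau$ and insert $u,v$ in \eqref{ales}. After division by $\lambda$, \eqref{small} yields
\[
\Big|\int_{\R^n}\zeta_0\cdot A^\eps\,e^{\Phi}e^{-i\xi\cdot x}dx\Big|\lesssim\tau^{-\sigma/3}.
\]
The factor $e^\Phi$ can be dropped, by an observation of Eskin and Ralston; see \cite{KU}. Indeed, $\zeta_0\cdot A^\eps(e^\Phi-1)=i\zeta_0\cdot\nabla(e^\Phi-1-\Phi)$. In each plane parallel to $\omega_1,\omega_2$ the function $e^\Phi-1-\Phi$ decays quadratically and $e^{-i\xi\cdot x}$ is constant, so this term integrates to zero.

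Changing the sign of $\omega_2$ and adding, we find $|\omega_1\cdot\widehat A(\xi)|\lesssim\tau^{-\sigma/3}$ for all unit $\omega_1\perp\xi$ and $|\xi|\le\tau^{1/3}$. Write $A=A^{\rm sol}+\nabla\psi$ in $\R^n$, with $\psi=\Delta^{-1}\dv A$. For $1\le R\le\tau^{1/3}$ we obtain
\[
\|A^{\rm sol}\|_{L^2(\R^n)}\lesssim R^{n/2}\tau^{-\sigma/3}+R^{-\sigma}.
\]
Thus $\|dA\|_{H^{-1}(\R^n)}\lesssim\|A^{\rm sol}\|_{L^2}\lesssim\tau^{-c}$ for some $c>0$. Interpolation with the bound for $dA$ in $H^\sigma(\Omega)$ gives the magnetic part of Theorem \ref{pot}.

\subsection{The electric potential}

The function $\psi$ is bounded, and $A^{\rm sol}$ is bounded in $L^{4n}(\R^n)$. By interpolation,
\[
\|A^{\rm sol}\|_{L^2}+\|A^{\rm sol}\|_{L^{2n}}\lesssim\eta,\qquad\eta=\tau^{-c'},
\]
for some $c'\in(0,1)$. The exterior of $\Omega$ is connected. In it $\nabla\psi=-A^{\rm sol}$, and $\psi\to0$ at infinity. By the Sobolev inequalities, $\|\psi\|_{W^{1,2n}(B\setminus\overline\Omega)}\lesssim\eta$ for a fixed ball $B\supset\overline\Omega$.

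Subtract from $\psi$ an extension of this restriction of norm $O(\eta)$. We obtain a uniformly bounded $\psi_0\in W_0^{1,2n}(\Omega)$ such that $G=A-\nabla\psi_0$ satisfies $\|G\|_{L^{2n}(\Omega)}\lesssim\eta$. The factor $e^{i\psi_0}$ does not change traces. Hence
\begin{align*}
\la Tu,v\ra&=\cE_1(u,e^{i\psi_0}v)-\cE_2(e^{i\psi_0}u,v)\\
&=\int_\Omega e^{i\psi_0}\Big(quv+iG\cdot\big(u(\nabla-iA_2)v-v(\nabla+iA_1)u\big)\Big)dx .
\end{align*}
The term containing $G$ is $O(\eta\lambda^2)$ by Sobolev's inequality. Moreover, the function
\[
i\psi_0+\Phi=-i\,\mathcal C\big(\zeta_0\cdot(A^\eps-A+G)\big)
\]
is bounded and has norm $O(\eps^\sigma+\eta)$ in $L^2(\Omega)$. With \eqref{small} we arrive at
\[
|\widehat q(\xi)|\lesssim\lambda^{-\sigma/3}+\eta\lambda^2,\qquad|\xi|\le\lambda^{1/3}.
\]
This time we choose $\lambda=\eta^{-1/3}\le\tau$. Then $\|q\|_{L^2}\lesssim R^{n/2}\lambda^{-\sigma/3}+R^{-\sigma}$ for $1\le R\le\lambda^{1/3}$. For a suitable $R$ this is a negative power of $|\log\delta|$, and Theorem \ref{pot} is proved. \qed

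\appendix
\section{The three balls inequality}

The following statement is well known. We show how to reduce it to the classical Carleman estimate, because a bounded magnetic potential produces a term in divergence form. Here $B_R=B(0,R)$.

\begin{prop}\label{A3}
Let $R>1$. Let $a$ be real, symmetric and $M$-Lipschitz on $B_{2R}$, with $M^{-1}\le a\le M$. Let $Z_1,Z_2,V$ be complex and bounded by $M$. There are $C$ and $\alpha\in(0,1)$, depending on $n,M,R$, such that each $u\in H^1(B_{2R})$ with $\dv(a\nabla u+Z_1u)=Z_2\cdot\nabla u+Vu$ satisfies
\[
\|u\|_{L^2(B_R)}\le C\|u\|_{L^2(B_1)}^\alpha\|u\|_{L^2(B_{2R})}^{1-\alpha}.
\]
\end{prop}

\begin{proof}
Extend $a$ to $\R^n$ with the same bounds, and let $\cL_0=\dv(a\nabla\,\cdot\,)$. Put
\[
\varphi=e^{-\lambda|x|^2},\qquad\|v\|_\tau=\|e^{\tau\varphi}\nabla v\|_{L^2}+\tau\|e^{\tau\varphi}v\|_{L^2}.
\]
For a fixed large $\lambda$ and all large $\tau$, one has
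\begin{equation}\label{carl}
\tau^{1/2}\|v\|_\tau\le C\|e^{\tau\varphi}\cL_0v\|_{L^2}
\end{equation}
for $v\in H^2$ with compact support in $\mathcal A=\{1/4<|x|<3R\}$. See \cite[Chapter VIII]{Ho}; the constants involve only ellipticity and a bound for $\nabla a$, so Lipschitz coefficients are allowed.

Suppose next that $v\in H^1$ and $\cL_0v=f+\dv g$, where $f,g\in L^2$ and $v,f,g$ are supported in $\{1/2\le|x|\le2R\}$. For a large constant $b$, solve $\cL_0w-b\tau^2w=\dv g$ in $H^1(\R^n)$. Testing with $e^{2\tau\varphi}\overline w$ gives $\|w\|_\tau\le C\|e^{\tau\varphi}g\|_{L^2}$. Let $\chi_0\in C_c^\infty(\mathcal A)$ equal one near $\{1/2\le|x|\le2R\}$. Then
\[
\cL_0(v-\chi_0w)=f-b\tau^2\chi_0w-[\cL_0,\chi_0]w\in L^2 .
\]
So $v-\chi_0w\in H^2$, and \eqref{carl} implies
\[
\tau^{1/2}\|v\|_\tau\le C\big(\|e^{\tau\varphi}f\|_{L^2}+\tau\|e^{\tau\varphi}g\|_{L^2}\big).
\]

Apply this to $v=\chi u$, with $g=-Z_1v$. Here $\chi$ is supported in $\{1/2<|x|<7R/4\}$ and equals one on $\{3/4\le|x|\le3R/2\}$. The terms in which $\chi$ is not differentiated contribute $O(\|v\|_\tau)$ and are absorbed. The others are estimated by Caccioppoli's inequality. Since $\varphi$ is strictly decreasing in $|x|$, we get
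\[
\|u\|_{L^2(B_R)}\le C\big(e^{C\tau}\|u\|_{L^2(B_1)}+e^{-c\tau}\|u\|_{L^2(B_{2R})}\big)
\]
for all large $\tau$. Optimizing in $\tau$ gives the result.
\end{proof}

\end{document}
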